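\documentclass[11pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linktocpage]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\providecommand{\C}{}
\renewcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\h}{\mathbf{H}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\ep}{\epsilon}
\newcommand{\giv}{\,|\,}

\begin{document}

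\title{Convergence of the flow lines of the six-vertex model to SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be the height function of the six-vertex model on $\Z^2$ with weights $a=b=1$ and $c\in[\sqrt3,2]$, and consider the lattice paths which leave each face $f$ in the direction $i^{H(f)}$. We show that, jointly with $H$, these paths converge to the imaginary geometry flow lines of the limiting Gaussian free field. In particular, each of them converges to a whole-plane $\SLE_\kappa(2-\kappa)$. It follows that the Peano curve which they define converges in measure to space-filling $\SLE_{\kappa'}$. Here $\kappa'=16/\kappa$ takes the value predicted by Kenyon, Miller, Sheffield, and Wilson, and ranges over the interval $[(28+8\sqrt{10})/3,\,12+8\sqrt2]$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\parindent 0 pt
\setlength{\parskip}{0.20cm plus1mm minus1mm}

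\section{Introduction}

The curves $\SLE_\kappa$ were introduced by Schramm \cite{Sch} in order to describe the interfaces of critical planar lattice models. The classical models have $\kappa\in[2,8]$, and both ends of this range come from the uniform spanning tree: its branches converge to $\SLE_2$ and its Peano curve converges to $\SLE_8$ \cite{LSW}. Imaginary geometry \cite{IG1,IG4} extends this picture to every $\kappa\in(0,4)$. It interprets $\SLE_\kappa$ as a flow line of the formal vector field $e^{ih/\chi}$, where $h$ is a Gaussian free field (GFF) and $\chi=2/\sqrt\kappa-\sqrt\kappa/2$. The flow lines from different points form a tree, whose Peano curve is the space-filling $\SLE_{\kappa'}$ with $\kappa'=16/\kappa$. This theory needs no lattice. Ambrosio and Miller \cite{AM} even used it to construct $\SLE_8$ without the spanning tree, by proving tightness of the space-filling curves as $\kappa'\uparrow8$. The opposite question is which lattice models this continuous family of curves describes when $\kappa'\neq8$.

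Kenyon, Miller, Sheffield, and Wilson \cite{KMSW} proposed an answer. They associated a tree and a Peano curve with a six-vertex configuration, and conjectured that the curve converges to space-filling $\SLE_{\kappa'}$, with $\kappa'$ varying over $(4,12+8\sqrt2]$ as the vertex weights vary. We will describe the tree in terms of the height function.

Identify the faces of the square lattice with $\Z^2\subseteq\C$. A \emph{height function} is a map $H\colon\Z^2\to\Z$ which changes by $\pm1$ between neighbors and satisfies $H(f)\equiv\re f+\im f$ modulo $2$. The six-vertex model with $a=b=1$ gives weight $c$ to each $2\times2$ block on which $H$ is constant along both diagonals. We let $\p$ be its infinite-volume measure of slope zero, under which $H$ is defined up to a global multiple of $4$. Define $\chi$, and hence $\kappa$ and $\kappa'$, by
\[ \chi^2=\frac8\pi\arcsin\frac c2,\qquad\text{and set}\qquad h_\delta(z)=\frac{\pi\chi}2H([z/\delta]),\]
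where $[w]$ is the face nearest to $w$. Duminil-Copin, Kozlowski, Lammers, and Manolescu \cite{DKLM} recently proved that for $c\in[\sqrt3,2]$,
\begin{equation}
\label{eqn:gff}
h_\delta\to h\quad\text{in law as }\delta\to0,
\end{equation}
where $h$ is the whole-plane GFF with covariance $-\log|z-w|$, and the fields are paired with finitely many smooth test functions of mean zero.

For $k\in\Z$, a \emph{path of angle $k$} is a lattice path satisfying
\begin{equation}
\label{eqn:walk}
f_{j+1}=f_j+i^{H(f_j)+k}.
\end{equation}
This is a lattice version of the equation $\eta'=e^{i(h/\chi+k\pi/2)}$. Such a path turns by $\pm\pi/2$ at every step, and its total turning is $\pi/2$ times the change in $H$. It therefore never closes up, and the paths of a given angle form a spanning forest. Let $\eta^\delta_{z,k}$ be the infinite path of angle $k$ from $[z/\delta]$, scaled by $\delta$. Let $\eta_{z,\theta}$ be the flow line of $h$ from $z$ with angle $\theta$, measured from the positive real axis. It is a whole-plane $\SLE_\kappa(2-\kappa)$ which is determined by $h$ modulo $2\pi\chi$ \cite{IG4}. Our first main result identifies the scaling limit of the lattice paths.

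\begin{theorem}
\label{thm:flow}
Fix $c\in[\sqrt3,2]$, points $z_1,\ldots,z_N\in\C$, and $k_1,\ldots,k_N\in\Z$. As $\delta\to0$, the tuple $(h_\delta,\eta^\delta_{z_1,k_1},\ldots,\eta^\delta_{z_N,k_N})$ converges in law to $(h,\eta_{z_1,k_1\pi/2},\ldots,\eta_{z_N,k_N\pi/2})$. Here the fields are taken modulo $2\pi\chi$, and the curves converge locally uniformly modulo reparameterization.
\end{theorem}

If we stop the rescaled paths of angle $0$ upon leaving $[-R,R]^2$ and wire the outside of this square, we obtain a spanning tree. Let $\eta'_{\delta,R}$ be its Peano curve, that is, the closed curve which runs between the tree and its planar dual. We parameterize it periodically by area, starting next to the origin. Let $\eta'$ be the whole-plane space-filling $\SLE_{\kappa'}$ which traces the tree of flow lines of $h$ with angle $0$ in the same direction \cite{IG4,DMS}, parameterized by area with $\eta'(0)=0$.

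\begin{theorem}
\label{thm:peano}
Fix $c\in[\sqrt3,2]$ and $T>0$. As $\delta\to0$ and then $R\to\infty$, the pair $(h_\delta,\eta'_{\delta,R}|_{[-T,T]})$ converges in law to $(h,\eta'|_{[-T,T]})$, where curves are given the topology of convergence in measure.
\end{theorem}

The topology in Theorem~\ref{thm:peano} is weaker than the uniform one. To improve it one would have to show that lattice paths which stay close together actually coalesce, and we do not prove this. The restriction on $c$ enters only through~\eqref{eqn:gff}; everything else in the proof is valid for $c\in[1,2]$.

Earlier proofs that a curve defined from a height function converges to a line of the GFF rest either on Wilson's algorithm, for $\kappa=2$ \cite{LSW,BLR}, or on the height gap lemma of Schramm and Sheffield \cite{SS}, for $\kappa=4$. We have neither, and we never compute the conditional law of $H$ given a lattice path. Instead we compare the lattice paths directly with the flow lines of the limiting field. Call a flow line a barrier if the lattice paths cannot cross it from right to left with matching winding. We show that if the flow lines of angle $\theta>0$ are barriers, then so are those of a slightly smaller angle. The reason is that, by reflection symmetry, the corridor between two flow lines of angle $\theta$ is blocked for the lattice paths with positive probability at every scale. Blocked corridors serve as shortcuts from one barrier to another, and the places where a shortcut is needed form a set of dimension close to zero. A bootstrap shows that flow lines of large angle are barriers, and so all positive angles give barriers.

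The plan of improving an optimal bound by local shortcuts goes back to Aizenman and Grimmett \cite{AG}, and is close in spirit to the uniqueness proof of Gwynne and Miller \cite{GM} for the Liouville quantum gravity metric. We also need to know that microscopic events interact locally with the limiting field. For this we use reflection positivity and analytic continuation as in the Reeh--Schlieder theorem \cite{RS}; transfer matrix analyticity is also central to \cite{DKLM}.

\subsection*{Outline}

Section~\ref{sec:prelim} contains the topological notions and the facts about the six-vertex model and imaginary geometry that we use. In Section~\ref{sec:height} we show that distant local events decouple when we condition on the limiting field. We construct shortcuts in Section~\ref{sec:shortcuts} and use them in Section~\ref{sec:crossing} to determine how lattice paths can cross flow lines. Theorems~\ref{thm:flow} and~\ref{thm:peano} are deduced in Section~\ref{sec:convergence}.

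\section{Preliminaries}
\label{sec:prelim}

\subsection{Framed arcs}
\label{subsec:frames}

We need a notion of winding which applies to both lattice paths and fractal curves. A \emph{framing} of a simple arc $\gamma\colon[0,1]\to\C$ is a continuous branch $\alpha(s,t)$ of $\arg(\gamma(t)-\gamma(s))$ for $s<t$. We write $\alpha(\gamma)=\alpha(0,1)$. Framings pass to subarcs, extend uniquely from subarcs, and are carried along by isotopies. If $\gamma(0)$ lies on the boundary of the convex hull of $\gamma$, then $\alpha(0,t)$ stays in an interval of length $\pi$. The analogous statement holds for $\gamma(1)$.

A \emph{chart} is an orientation preserving embedding $q$ of a neighborhood of $[-1,1]^2$, together with a continuous branch of $\arg((q(w)-q(z))/(w-z))$. Subtracting this branch from $\alpha$ pulls framed arcs back, and we describe arcs in a chart through their pullbacks. A framed arc \emph{traverses} the chart if it runs inside $\{|\im z|<1\}$ from the left of the square to its right, its endpoints are its leftmost and rightmost points, and $|\alpha(\gamma)|<\pi/2$. A framed arc in the square which joins the two horizontal sides is a \emph{crossing of class $j$} if $\alpha(\gamma)\in(j\pi,(j+1)\pi)$. Crossings of even class go from the right of a traversing arc to its left. Those of class $0$ are called \emph{upward}.

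The class of a crossing can be read off at either endpoint. It is therefore inherited by the part before the first visit, or after the last visit, to an arc which separates the horizontal sides. In particular, an upward crossing of a chart contains an upward crossing of any sufficiently thin chart around a traversing arc. This allows us to work with a countable family of polygonal charts.

\begin{lemma}
\label{lem:chain}
Suppose that a chart $U$ is a chain of charts $U_1,\ldots,U_N$ with the induced framings, arranged like the rectangles which cover the straight pieces of a simple lattice path: consecutive ones overlap in a corner square and the others are disjoint. Then each upward crossing of $U$ contains an upward crossing of some $U_i$.
\end{lemma}
\begin{proof}
Choose a corner. It splits $U$ into two shorter chains which overlap in the corner square. If the chain turns left there, the crossing starts on the lower side of one of these two chains, and we stop it when it first reaches the upper side of that chain. If the chain turns right, the crossing ends on the upper side of one of them, and we keep the part after its last visit to the lower side of that chain. Now use induction.
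\end{proof}

We frame a path of angle $k$ so that its step from $f$ has direction $\frac\pi2(H(f)+k)$. Lowering this framing by $2\pi$ gives a path of angle $k-4$. The time reversal of a path of angle $k$, with the framing lowered by $\pi$, will be called a \emph{reversed path of angle $k-2$}. Paths and reversed paths are the two \emph{types}.

\begin{lemma}
\label{lem:noncrossing}
Let $\ell,\ell'$ have the same type and have angles $k\le k'$. Then $\ell$ is not an upward crossing of a chart traversed by $\ell'$.
\end{lemma}
\begin{proof}
Reversing both if necessary, we may assume that they are paths. If $k=k'$ they merge upon meeting. Let $k<k'$, and measure directions in units of $\pi/2$. Suppose that an upward crossing $\ell$ first meets $\ell'$ at $f$. Then $\ell'$ leaves $f$ in direction $d=H(f)+k'$ and arrives in direction $d'=d\pm1$, while the direction of arrival of $\ell$ lies strictly between $d'$ and $d+2$. The latter direction equals $H(f)\pm1+k\le d$. This forces $d'=d-1$ and $k=k'-1$, so that $\ell$ leaves $f$ in direction $d-1$, on the right of $\ell'$. We can push $\ell$ off $\ell'$ near $f$ and repeat. Thus $\ell$ never gets to the left of $\ell'$.
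\end{proof}

\subsection{The six-vertex model}
\label{subsec:sixv}

The following facts hold for $c\in[1,2]$; see \cite{Lis,DKMO,GL,DKLM}. A \emph{circuit} is a nearest neighbor circuit of faces.

\begin{enumerate}[(V1)]
\item The law of $H$ modulo $4$ is the limit of the measures with flat boundary values along any exhaustion. It is invariant under all parity preserving maps $H\mapsto\pm H\circ g+m$ with $g$ a lattice isometry.
\item The model is Markov across circuits, and is stochastically increasing in its boundary values.
\item Give each even face the sign $\sigma=+$ or $-$ according to whether $H\equiv0$ or $2$ modulo $4$. In each $2\times2$ block, declare the even diagonal open if $H$ differs on the odd diagonal, closed if $H$ differs on the even diagonal, and open with probability $1/c$ otherwise. This defines a percolation $\omega=\omega^+\cup\omega^-$, along whose clusters $H$ is constant. Given $(\sigma,\omega)$, the values of $H$ modulo $4$ on the dual clusters are independent and uniform in $\{1,3\}$. Given an open circuit at height $m$, the inside is independent of the outside and has the \emph{flat} law, under which $H-m$ is symmetric. Boundary values which are at least $m$ dominate this flat law. Conditional laws of $(\sigma,\omega^+,-\omega^-)$ in a finite region are positively associated and increasing in the boundary condition.
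\item A rectangle of given shape, at distance comparable to its size from the boundary, is crossed by $\omega^+$ with probability bounded below, uniformly in the boundary condition for $(\sigma,\omega)$. The same holds for $\omega^-$. (This is the circuit estimate of \cite{DKMO} combined with (V3).)
\end{enumerate}

By composing with a unit translation, which is invisible in the limit, we can ignore the parity restriction in (V1). The law of $H$ modulo $4$ is \emph{reflection positive} across horizontal, vertical, and diagonal lines through the centers of faces. For the first two this is the Markov property in symmetric domains. For a diagonal, the blocks centered on the line couple the two sides through the identity matrix or through $\left(\begin{smallmatrix}c&1\\1&c\end{smallmatrix}\right)$, which is positive semidefinite as $c\geq1$.

\subsection{Imaginary geometry}
\label{subsec:ig}

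Note that $\kappa\le4/3$ when $c\geq1$. Set $\lambda=\pi/\sqrt\kappa$ and $\lambda'=\lambda-\pi\chi/2$. Our flow lines of $h$ are those of $h-\pi\chi/2$ in the convention of \cite{IG1,IG4}. They are simple and locally determined by the field. Given a flow line of angle $\theta$, the field is a GFF with boundary values $\mp\lambda'+\chi(w-\theta)$ on its left and right sides, where $w$ is its winding. Once we choose a representative of $h$, this formula defines a framing. A \emph{$\theta$-arc} is a subarc, framed in this way, of a flow line of angle $\theta$ from a rational point, not containing the starting point. Changing the representative of $H$ or $h$ shifts all framings by the same amount, so comparisons between framings are well defined. We use the following results.

\begin{enumerate}[({I}1)]
\item \emph{Interaction} (\cite[Theorem~1.5]{IG1}, \cite[Theorems~1.7 and~1.9]{IG4}). Suppose that a flow line of angle $\theta$ hits the right side of one of angle $\theta'$ with compatible winding. They merge if $\theta=\theta'$, the first crosses the second if $\theta-\theta'\in(0,\pi)$, and they bounce if $\theta'-\theta\in(0,\theta_{\rm c})$, where $\theta_{\rm c}=\pi\kappa/(4-\kappa)\le\pi/2$. No other contacts occur, and two flow lines cross at most once. Flow lines from the boundary are ordered by their starting points and angles.
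\item \emph{Steering} (\cite[Lemmas~3.8 and~3.9]{IG4}, \cite[Lemmas~2.3--2.5]{MW}). Given finitely many flow lines, a further flow line follows any prescribed simple path with positive probability. The path may end on the boundary or on an earlier line if (I1) allows such a contact.
\item \emph{Pockets} (\cite[Section~4.3]{IG4}). The flow lines of angles $\theta$ and $\theta+\pi$ from a sufficiently fine grid cut any bounded region into arbitrarily small pockets. Hence, up to short initial pieces, the $\theta$-arcs of diameter at least $d$ in this region are contained in finitely many flow lines.
\end{enumerate}

We also use standard absolute continuity, as in \cite[Lemma~3.1]{AM}. Two GFFs have equivalent laws on a region where their domains and boundary values agree, with controlled second moments for the densities. The restrictions of a GFF to two sets at positive distance have a joint law which is equivalent to the product law. If $v_n\to0$ in the Dirichlet norm, then $\Phi(h+v_n)\to\Phi(h)$ in probability for every measurable $\Phi$.

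\begin{lemma}
\label{lem:local}
The following hold a.s.
\begin{enumerate}[(i)]
\item In every subarc of a flow line of angle $\theta$, arbitrarily short flow lines of angle $\theta$ from rational points merge in from both sides, and arbitrarily short $(\theta+\pi/2)$-arcs cross.
\item Any fixed point is surrounded by arbitrarily small \emph{gates}: triangles formed by two $0$-arcs which merge and a $\pi/2$-arc which crosses both.
\item Every point of $\C$ is surrounded by arbitrarily small \emph{polygons}: Jordan curves made of finitely many arcs with angles in $\frac\pi2\Z$, in which consecutive sides cross each other.
\end{enumerate}
\end{lemma}
\begin{proof}
The structures in (i) and (ii) occur with positive probability at a given scale by (I2). They then occur at arbitrarily small scales by scale invariance and the triviality of the germ $\sigma$-algebra. For (i) we apply this at a boundary point of the complement of the line, in a conformal coordinate. In the same way, a fixed $z$ is surrounded by arbitrarily small polygons which $\eta_{z,0}$ and $\eta_{z,\pi}$ leave by crossing sides of angle $\pi/2$.

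By (I3), every point is surrounded by a small Jordan curve made of flow lines of angles $0$ and $\pi$, whose corners are grid points and merging points. We cut off each grid point using one of the polygons just found. Near a merging point $y$, the field in the wedge between the two lines has constant boundary values on either side of $y$ in a conformal coordinate. By scale invariance, transversal flow lines started on one side close to $y$ hit the other side close to $y$. A transversal arc as in (i) which enters the wedge between two of them is trapped, so it crosses both lines near $y$. We use it to cut off this corner.
\end{proof}

By (i), the existence of a $\theta$-arc which follows a given path is determined by the field near that path. Finally, we record a Gaussian H\"older inequality.

\begin{lemma}
\label{lem:holder}
There is a constant $C_0$ such that the following is true. Let $u$ be a zero boundary GFF on an open subset of $\h$, and let $F_k\geq0$ be determined by $u$ on $\{100^k<|z|<10\cdot100^k\}$. Then $\E\prod_kF_k\le\prod_k(\E F_k^{C_0})^{1/C_0}$.
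\end{lemma}
\begin{proof}
Let $P_k$ be the projection onto the Gaussian subspace corresponding to the $k$th half-annulus. By \cite[Theorem~1]{CDP}, the inequality holds whenever $\sum_kP_k\le C_0$. Let $\phi_k$ be a cutoff function equal to $1$ on the $k$th half-annulus, with the supports disjoint. Then $\|P_kv\|_\nabla\le\|\phi_kv\|_\nabla$. Since $v$ vanishes on $\R$, the Poincar\'e inequality bounds $\|\phi_kv\|_\nabla^2$ by a constant times the energy of $v$ on the support of $\phi_k$.
\end{proof}

\subsection*{Notation}

Squares are parallel to the axes, and $tQ$ is the concentric dilation of $Q$ by $t$. We write $\ol H_Q$ and $\ol h_Q$ for averages against a fixed radial bump function scaled to $Q$. An event is \emph{local in $Q$} if it is determined by $H|_Q$ modulo $4$. An arc \emph{follows} a framed path if it is within a small fixed distance of it, uniformly modulo reparameterization, and has the corresponding framing. The constants $C$ and $p$ may change from line to line.

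\section{Uniform estimates for the height function}
\label{sec:height}

The goal of this section is Proposition~\ref{prop:decouple}, which says that local events in separated squares are unlikely to fail all at once, even after conditioning on the limiting field. Section~\ref{subsec:mixing} contains the lattice estimates and Section~\ref{subsec:markov} contains a Markov property of the limit. The later sections use only Lemma~\ref{lem:peierls} and Propositions~\ref{prop:markov} and~\ref{prop:decouple}.

\subsection{Mixing}
\label{subsec:mixing}

All squares in this subsection are large in lattice units. Call a path, with diagonal steps allowed, \emph{long} if its diameter is at least a tenth of the side of $Q$. Let $\osc(Q)$ be the largest value of $m-m'$ such that $5Q$ contains a long path on which $H\geq m$ and one on which $H\le m'$. Let $m(Q)$ be the largest $m$ such that $5Q\setminus4Q$ contains a long path on which $H\geq m$. If $\osc(Q)\le M$, then planar duality shows that each of $2Q\setminus Q$ and $4Q\setminus3Q$ contains a circuit surrounding $Q$ with values within $M+2$ of $m(Q)$. For a given $M$, we let $O(Q)$ be the outermost such circuit in $4Q\setminus3Q$, if there is one. The Markov property applies to $O(Q)$.

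\begin{lemma}
\label{lem:osc}
The event $\{\osc(Q)>M\}$ is contained in an event determined by $(\sigma,\omega)$ on $6Q$ whose conditional probability given $(\sigma,\omega)$ off $7Q$ is at most $Ce^{-pM}$. Moreover, the variables $m(Q)-\ol H_Q$ are tight.
\end{lemma}
\begin{proof}
If $\osc(Q)>M$, then there are open paths of diameter comparable to that of $Q$ at $M/2-2$ consecutive even heights. A fixed fraction of them cross one rectangle from a bounded family. This rectangle is then crossed vertically by at least $pM$ open paths with alternating signs. We explore these from the left. By (V3) and (V4), an $\omega^+$ crossing which has just been discovered is joined to the right side by an $\omega^+$ path with conditional probability at least $p$. In that case there is no further $\omega^-$ crossing. This proves the first claim.

By (V2) and (V3), given $O(Q)$ and everything outside it, each of the inequalities $\ol H_Q\geq m(Q)-M-4$ and $\ol H_Q\le m(Q)+M+4$ has probability at least $1/2$. Let $Q'$ be a nearby translate of $Q$ disjoint from $5Q$. As $\ol H_Q-\ol H_{Q'}$ is tight by~\eqref{eqn:gff}, so is $m(Q)-\ol H_{Q'}$, and hence so is $m(Q)-\ol H_Q$.
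\end{proof}

\begin{lemma}
\label{lem:harnack}
For each $M$ there exists $C$ such that the following is true. Let $\xi,\xi'$ be boundary values in $[-M,M]$ on two circuits in $4Q\setminus3Q$ surrounding $Q$. Let $A$ be determined by $H|_Q$, and let $T$ be the event that $2Q\setminus Q$ contains a circuit surrounding $Q$ with values in $[-M,M]$. Then $\p^\xi[A\cap T]\le C\,\p^{\xi'}[A\cap T]$.
\end{lemma}
\begin{proof}
Divide $3Q\setminus2Q$ into concentric rings $R_0,\ldots,R_4$, from the inside out. An \emph{$m$-loop} is an open circuit at height $m$ surrounding $Q$. Consider the region between two circuits with values in $[-M,M]$, one in $2Q\setminus Q$ and one in $4Q\setminus3Q$. We claim that $R_1$ and $R_3$ both contain $0$-loops with probability at least $p(M)$.

Suppose first that the region is bounded instead by two $m$-loops. Given $(\sigma,\omega)$, the heights of the successive loops perform a simple random walk with a step $\pm2$ at each change of sign, conditioned to return to $m$. By (V4), each $R_i$ contains any given number of sign changes with probability bounded below. The total number of sign changes has a geometric tail. Indeed, by (V3) and (V4), a loop having the sign of the inner boundary is joined to it by an open path with probability at least $p$. Hence any prescribed even heights close to $m$ are realized by loops in $R_0,\ldots,R_4$ with probability bounded below.

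In the general case, this and monotonicity show that $R_0$ and $R_4$ contain circuits with $H\geq M+3$ with probability bounded below. These circuits are separated from the boundary by $m$-loops, where $m$ is the even integer in $(M,M+2]$. We condition on the outermost and innermost $m$-loops and apply the first case. This proves the claim. The same proof applies when there is no inner circuit.

We apply the claim after conditioning on the innermost circuit realizing $T$ and on its inside. It follows that $\p^\xi[A\cap T]$ is comparable to
\begin{align*}
\sum_{\gamma,\gamma'}\ &\p^\xi[\gamma\text{ is the outermost $0$-loop in }R_3]\cdot\mu_\gamma[\gamma'\text{ is a $0$-loop}]\\
&\cdot\mu_{\gamma'}[A\cap T,\ \gamma'\text{ is the innermost $0$-loop in }R_1],
\end{align*}
where $\mu_\gamma$ is the flat law at height $0$ inside $\gamma$. The first factors have a sum between $p(M)$ and $1$. It thus suffices to show that the second factor is independent of $\gamma$ up to constants. Given $\gamma'\subseteq\omega^+$, the loops $\gamma$ and $\gamma'$ are joined by $\omega^+$, and so have the same height, with probability at least $p$. Also, let $\gamma_2$ be the outer boundary of $R_2$. Then $\mu_\gamma[\gamma'\subseteq\omega^+]\le\mu_{\gamma_2}[\gamma'\subseteq\omega^+]$ by monotonicity. The reverse inequality holds up to a constant, by conditioning on the outermost $\omega^+$ circuit in $R_2$.
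\end{proof}

\begin{lemma}
\label{lem:peierls}
For each $\ep>0$ there exists $\ep'>0$ such that the following is true. If $7Q_1,\ldots,7Q_n$ are disjoint and each $A_i$ is local in $Q_i$ with $\p[A_i]\le\ep'$, then $\p[\bigcap_iA_i]\le\ep^n$.
\end{lemma}
\begin{proof}
We sum over the set $S$ of indices with $\osc(Q_i)>M$, and condition on everything outside the circuits $O(Q_i)$ for $i\notin S$. By Lemma~\ref{lem:harnack}, each $i\notin S$ contributes a factor of at most $C(M)\ep'$. By Lemma~\ref{lem:osc}, the total is at most $(Ce^{-pM}+C(M)\ep')^n$. Choose $M$ and then $\ep'$.
\end{proof}

\subsection{The Markov property of the limit}
\label{subsec:markov}

From now on the lattice has mesh $\delta_n\to0$. Suppose that we are given countably many sequences of events, each local in a fixed square of $\C$. We pass to a subsequence along which their indicators converge in law jointly with $h_{\delta_n}$ modulo $2\pi\chi$, and couple so that the convergence is almost sure. We refer to the limiting events as local events too. They need not be determined by $h$.

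\begin{proposition}
\label{prop:markov}
The limit $h$ is a whole-plane GFF modulo $2\pi\chi$. If $2Q_1,\ldots,2Q_N$ are contained in disjoint dyadic squares and $A_i$ is local in $Q_i$, then $\p[\bigcap_iA_i\giv h]$ is determined by the restriction of $h$ to $\bigcup_iQ_i$.
\end{proposition}
\begin{proof}
Let $X$ be a bounded continuous function of finitely many variables $(h_{\delta_n},\Delta\phi_j)$, with the $\phi_j$ smooth and compactly supported, centered so that its limit has mean zero. Let $Y_1,\ldots,Y_m$ be sequences of uniformly bounded local observables with compact supports. We call the configuration $(X,Y_1,\ldots,Y_m)$ \emph{null} if $\E[X\prod_iY_i]\to0$. Lines below are horizontal, vertical, or diagonal, and separation is always with a positive gap.

\emph{(a) If a line separates $X$ from all of the $Y_i$, then the configuration is null.} Indeed, let $X^*$ be the reflection of $X$. By reflection positivity, $|\E[X\prod_iY_i]|^2\le C\,\E[XX^*]$. This tends to $0$ by~\eqref{eqn:gff}, because the pairings of a GFF with Laplacians of disjointly supported functions are independent.

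\emph{(b) Suppose that a line separates the observables into two groups, and that the configuration becomes null whenever one group is moved sufficiently far away perpendicularly to the line. Then it is null.} Indeed, reflection positivity and translation invariance express the expectation, as a function of the gap $t$, in the form $\int_0^\infty e^{-tE}\,d\nu_n(E)$, where the $\nu_n$ have bounded total variation. By Vitali's theorem, convergence to $0$ for all large $t$ implies convergence to $0$ for all $t>0$.

We claim that the configuration is null whenever $X$ can be isolated by successive horizontal and vertical cuts, where each cut splits the group which currently contains $X$. We use induction on the number of cuts, and allow an additional group $G$ lying above and to the right of all of the others. With no cuts, the claim is (a). Otherwise the first cut separates a group $G'$ from the group $G''$ containing $X$. If $G'$ is to the right of $G''$, we move $G\cup G'$ far to the right and then far to the northeast. The induction hypothesis now applies to $G''$, so two applications of (b) give the claim. The case that $G'$ is above $G''$ is symmetric. If $G'$ is to the left, we move it far to the left and then far to the northwest, after which it is above $G''$. The case that $G'$ is below is symmetric.

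Consider a partition of the plane into rectangles, obtained by successive cuts which miss the squares $Q_i$. Let $R$ be a bounded rectangle of the partition which contains no $Q_i$. Finitely many lines carry no information about a GFF. The claim therefore shows that the zero boundary part of $h$ in $R$ is independent of the $A_i$ together with $h$ modulo $2\pi\chi$ off $R$. Taking $R$ large, with no $Q_i$, shows that the additive constant of $h$ is uniform modulo $2\pi\chi$ and independent of the gradient. In general it shows that $\p[\bigcap_iA_i\giv h]$ is unchanged by adding to $h$ a smooth function supported in $R$. Our assumption on the squares implies that every point off $\bigcup_iQ_i$ is interior to such a rectangle for some partition. A partition of unity completes the proof.
\end{proof}

\begin{proposition}
\label{prop:decouple}
For each $\ep>0$ there exists $p>0$ such that the following is true. Suppose that $64Q_1,\ldots,64Q_N$ are disjoint dyadic squares, that $B_i$ is local in $Q_i$, and that $b_i=\p[B_i\giv h]$. Let the event $E$ and the set $S\subseteq\{i:b_i\geq1/4\}$ be determined by $h$, with $|S|\geq2m$ on $E$. Then
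\[ \p[E,\ \text{no $B_i$ with $i\in S$ occurs}]\le(1-p)^m\,\p[E]+2^N\ep^m.\]
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:markov}, we may replace the pair $(E,S)$ by one which is sampled from its conditional law given $h$ on $\bigcup_iQ_i$. By approximation, it then suffices to prove the following lattice statement. Let $Z_i$ be a discretization of finitely many linear functionals of $H|_{Q_i}$, including $\ol H_{Q_i}$. Write $[Z_i]$ for $Z_i$ modulo adding a multiple of $4$ to $H$. We must prove the bound when $(E,S)$ depends only on the $Z_i$ and on independent randomness, and $\p[B_i\giv[Z_i]]\geq1/5$ for $i\in S$.

Let $O_i$ denote the circuit $O(Q_i)$ together with $m(Q_i)$ and the heights on the circuit. Call $i$ \emph{bad} if the circuit does not exist, or if $\p[B_i\giv[Z_i]]\geq1/5$ but $\p[B_i\giv O_i,Z_i]<p$. Given all of the $Z_i$ and everything outside the circuits, the interiors of the circuits are independent. So if fewer than $m$ indices are bad, the conditional probability that no $B_i$ with $i\in S$ occurs is at most $(1-p)^m$. Being bad is local in $5Q_i$. By Lemma~\ref{lem:peierls}, it is enough to show that it has arbitrarily small probability for suitable $M$ and $p$.

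Let $T$ be the event that $2Q_i\setminus Q_i$ contains a circuit with values within $M'$ of the discretized $\ol H_{Q_i}$. Let $G$ be the event that $T$ occurs, $O_i$ exists, and the heights on $O_i$ are also within $M'$ of this value. By Lemma~\ref{lem:osc} we can make $\p[G]$ as close to $1$ as we like. Outside an event of small probability, $G$ occurs, $\p[T\giv O_i,Z_i]\geq1/2$, and $\p[G\giv[Z_i]]\geq9/10$. By Lemma~\ref{lem:harnack}, $\p[B_i\giv T,O_i,Z_i]$ is then comparable to $\p[B_i\giv G,[Z_i]]$, with constants depending only on $M'$. The last quantity is at least $1/10$ if $\p[B_i\giv[Z_i]]\geq1/5$, which completes the proof.
\end{proof}

\section{Uniform estimates for shortcuts}
\label{sec:shortcuts}

We now show that shortcuts are available with positive probability (Lemma~\ref{lem:block}), and that a flow line which makes a large excursion from the boundary meets many of the places where they are available (Lemma~\ref{lem:trap}). It is essential that the constants do not depend on the angle $\theta$, or on the parameter $s$ below.

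Fix a type and a sequence of integers $(k_n)$ such that either $k_n\equiv0$ or $k_n\to-\infty$. A \emph{test path} is a path of this type, on the lattice of mesh $\delta_n$, with angle at most $k_n$. Fix $\theta_*\in(0,\pi/8)$. We call $\theta$ \emph{admissible} if $\theta\geq\theta_*$ or if $k_n\to-\infty$.

\subsection{Blocking a corridor}

For admissible $\theta$ we can write $\theta=\theta_1+m\pi/4$ with $\theta_1\in[\theta_*,3\pi/8]$ and $m\geq2k_n$ for all large $n$. Given a square $Q$, take coordinates centered at its center, rotated by $\pi/4$, and with unit equal to a tenth of its side. In these coordinates let $R=[-2,2]\times[-1,1]$, and let $\gamma_\pm$ be the segment from $-10\pm i/2$ to $10\pm i/2$. We frame $R$ and $\gamma_\pm$ by the direction $\pi/4$. Note that $R\subseteq Q$, while the ends of $\gamma_\pm$ are outside $Q$.

Choose the representative of the field with $|\ol h_Q+m\pi\chi/4|<\pi\chi$. For this representative, let $\CA_Q$ be the event that there are $\theta$-arcs which follow $\gamma_+$ and $\gamma_-$. Let $B_Q$ be the limit of the event that no test path crosses $R$ lengthwise with the framing of $R$. This is a local event. By Proposition~\ref{prop:markov}, $b_Q=\p[B_Q\giv h]$ is determined by $h|_Q$.

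\begin{lemma}
\label{lem:block}
There exists $p>0$, depending only on $c$, $\theta_*$, and the tolerance in the definition of $\CA_Q$, such that $\p[\CA_Q,\ b_Q\geq1/4]\geq p$.
\end{lemma}
\begin{proof}
Reflect in the horizontal line through the center of $Q$ and replace $H$ by $-H-m$. This preserves the law and our choice of representative. It exchanges lattice angles $k$ and $m-k$, and it exchanges $\theta$-arcs with $(\theta-2\theta_1)$-arcs. Denote the reflected events by $\CA_Q^*$ and $B_Q^*$.

Suppose that both $B_Q$ and $B_Q^*$ fail. Then a path of angle at most $k_n$ crosses $R$, and a path of angle at least $m-k_n\geq k_n$ crosses the reflection of $R$. The first contains an upward crossing of a chart traversed by the second, contradicting Lemma~\ref{lem:noncrossing}. So one of $B_Q,B_Q^*$ always occurs.

The event $G=\CA_Q\cap\CA_Q^*$ is symmetric and is determined by $h$. It has positive probability by (I2), since the required crossings are allowed by (I1) as $2\theta_1\in(0,\pi)$. By absolute continuity, $\p[G]$ is bounded below over $\theta_1\in[\theta_*,3\pi/8]$. Symmetry gives $\E[b_Q\one_G]\geq\p[G]/2$, and so $\p[G,\ b_Q\geq1/4]\geq\p[G]/4$.
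\end{proof}

\subsection{Large excursions}
\label{subsec:trap}

This subsection concerns only the GFF, and we use the angle convention of \cite{IG1}. Let $\vartheta>0$ be small and let $s=\vartheta\chi/\lambda$. Let $u$ be a GFF on $\h$ with constant boundary value $\lambda(s-1)$, and let $\eta$ be its flow line from $0$. This is an $\SLE_\kappa(-s;s-2)$, which travels to the right and bounces off $\R_+$. For $K,L\geq1$, let $T$ be the event that $\eta$ reaches height $L$ before hitting $[1,\infty)$ and before leaving $B(0,KL)$. Let $r_k=100^k$ and $N=\lfloor\log_{100}L\rfloor-1$.

A \emph{template} consists of a closed square $S\subseteq B(5i,1/10)$ and two disjoint parallel segments $\gamma_\pm\subseteq B(5i,1/5)$, with $\gamma_+$ on the left. The segments have a common framing in $[0,2\pi)$, pass through $S$, and end outside it. Fix finitely many templates and $p_0>0$. Suppose that for each $k\le N$ we are given one of these templates and an event $\CO_k$ determined by the field on $r_kS$, such that
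\begin{equation}
\label{eqn:template}
\p[\CO_k\text{ occurs and there are $0$-arcs following }r_k\gamma_\pm]\geq p_0
\end{equation}
for every GFF on $\h$ with boundary values in $[-10\lambda,10\lambda]$.

For each template we fix the following simple paths. The path $\Gamma_1$ runs from $2i$ to $8i$, contains $\gamma_+$ with its framing, and agrees with the imaginary axis outside $B(5i,1/2)$. The path $\Gamma_2$ starts with $\gamma_-$, runs just to the right of $\Gamma_1$ up to the circle $|z|=6$, and then goes clockwise along this circle into $B(6,1/4)$. The \emph{plug} is a short horizontal segment at height $5.7$ which crosses $\Gamma_1$ and $\Gamma_2$ from left to right. The \emph{arch} is the semicircle from $5.5$ to $6.5$. Fix a small $\theta_0>0$, depending only on $\kappa$, and assume that $\vartheta<\theta_0$. We say that scale $k$ is \emph{promising} if $\CO_k$ occurs and, after dividing by $r_k$:
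\begin{enumerate}[(a)]
\item $\eta$ stays in $B(0,4)$ until it starts to follow $\Gamma_1$, and then follows it up to height $7$;
\item a $0$-arc $\zeta$ follows $\Gamma_2$, and a $(-\theta_0)$-arc follows the plug;
\item the flow line of angle $\theta_0-\vartheta$ from $5.5$ follows the arch until it hits $\R$ near $6.5$.
\end{enumerate}

\begin{lemma}
\label{lem:trap}
Let $\beta=(1-2s/\kappa)(1-s/2)$. There exists $p>0$ such that for all $s\in(0,p)$,
\[ \p[T]\le C_KL^{-\beta}\quad\text{and}\quad\p[T,\text{ fewer than $pN$ scales are promising}]\le C_KL^{-\beta-p}.\]
The constants do not depend on $s$, on $L$, or on the events $\CO_k$.
\end{lemma}
\begin{proof}
\emph{Step 1: Change of measure.} Let $\rho=\kappa-2s$. Let $(g_t)$, $W$, and $V^L,V^R$ be the Loewner maps, driving function, and force points of $\eta$. By \cite[Theorem~6]{SW},
\[ M_t=\left(\frac{g_t'(1)}{g_t(1)-V_t^R}\right)^{\beta}(g_t(1)-W_t)^{\rho/\kappa}(g_t(1)-V_t^L)^{-s\rho/(2\kappa)}\]
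is a local martingale, and weighting by it adds a force point of weight $\rho$ at $1$. Under the weighted law $\wt\p$, the curve $\eta$ is the flow line of a GFF $\wt u$ whose boundary value on $(1,\infty)$ has been raised to $\lambda(\kappa-1-s)$. It does not hit $[1,\infty)$.

From now on we stop $\eta$ at the time $\tau$ when it reaches height $L$ or leaves $B(0,KL)$. On $T$, the fraction in $M_\tau$ is at least $1/4$ by the Koebe theorem, and $g_\tau(1)-V^L_\tau\le CKL$. Also $g_\tau(1)-W_\tau\geq L/C$, since a Brownian motion which comes down and circles the tip clockwise first hits $\eta$ on its right side. Thus $M_\tau\geq L^\beta/C_K$ on $T$. This gives the first bound. For every event $F$ it also gives
\begin{equation}
\label{eqn:tilt}
\p[T\cap F]\le C_KL^{-\beta}\,\wt\E\big[\one_T\,\p[F\giv\eta]\big].
\end{equation}

\emph{Step 2: A local event for $\wt u$.} Let $\psi$ be a smooth function equal to $1$ on $B(6,3/4)$ and supported in $B(6,4/5)$. Set $v_k=\wt u-\rho\lambda\psi(\cdot/r_k)$. This field has the same boundary values as $u$ near the rescaled arch. Let $G_k$ be the event that $v_k$ satisfies $\CO_k$, (b), and (c), and that, after dividing by $r_k$:
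\begin{itemize}
\item a flow line $\eta^1$ of angle $0$ from a rational point follows $\Gamma_1$;
\item the flow line of angle $\theta_0-\vartheta$ from $-3$, and those of angle $\vartheta-\theta_0$ from $3$ and from $7$, follow circles centered at $0$ until they hit $\eta^1$.
\end{itemize}
This event is determined by $\wt u$ on $\{r_k<|z|<10r_k\}$. By (I1), $\eta$ cannot cross the last three lines. On $G_k$, the first two of them therefore force $\eta$ to merge into $\eta^1$, so (a) holds. The third prevents $\eta$ from ever entering the support of $\psi(\cdot/r_k)$.

We claim that $\wt\p[G_k]\geq p$ for all small $s$ and large $k$. Consider first the limiting field $v$ obtained by rescaling and setting $s=0$, $k=\infty$. Its boundary values are $-\lambda$ on $\R_-$ and near the arch, and $\lambda(\kappa-1)\in(-\lambda,\lambda)$ near $3$ and $7$. For small $\theta_0$ all of the lines above can be started, and all of their contacts are allowed by (I1). Let $\CA$ be the event that there are $0$-arcs following $\gamma_\pm$, and let $G$ be the event above with $\CO_k$ left out.

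Condition on $v|_S$ and on two flow lines which realize $\CA$. The rest of $G$ takes place at positive distance from $S$. It thus has positive conditional probability, by (I2) and absolute continuity. Hence the measure $\p[\,\cdot\cap\CA]$ is absolutely continuous with respect to $\p[\,\cdot\cap G]$ on the $\sigma$-algebra of $v|_S$. So there is $p>0$ such that every event $\CO$ in this $\sigma$-algebra with $\p[\CO\cap\CA]\geq p_0/2$ has $\p[\CO\cap G]\geq2p$.

Now couple the rescaled $v_k$ with $v$ so that they differ by a deterministic function. We chose the angles so that, near the path of any one of our lines, $v_k+\chi\cdot(\text{its angle})$ differs from the corresponding field for $v$ by a function which vanishes on $\R$ and has Dirichlet norm $o(1)$, as $s\to0$ and $k\to\infty$. Each line therefore still follows its path, outside an event of probability $o(1)$.

The three contacts persist as well. For instance, the same reasoning shows that the line from $3$ still hits the flow line of angle $\vartheta$ with the same starting point as $\eta^1$. By (I1), $\eta^1$ lies between these two lines, so it passes through their point of contact. Since these error events do not involve $\CO_k$, the claim follows from~\eqref{eqn:template}.

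\emph{Step 3: Return to $u$.} We apply Lemma~\ref{lem:holder} to $F_k=\exp(-\one_{G_k})$. It shows that at least $2pN$ of the $G_k$ occur, outside an event of $\wt\p$-probability $Ce^{-pN}$, with a new value of $p$. If $\sum_k\wt\p[G_k\giv\eta]<pN$, then fewer than $2pN$ of them occur with conditional probability at least $1/2$. Consequently
\begin{equation}
\label{eqn:many}
\wt\p\Big[\sum_k\wt\p[G_k\giv\eta]<pN\Big]\le Ce^{-pN}.
\end{equation}

Given $\eta$, the fields $v_k$ and $u$ differ in law by the function $\rho\lambda(\varpi-\psi(\cdot/r_k))$, where $\varpi$ is the harmonic measure of $[1,\infty)$ in the complement of $\eta$. Suppose that $\wt\p[G_k\giv\eta]>0$. Then $\eta$ satisfies (a) and avoids the support of $\psi(\cdot/r_k)$, so this function vanishes on $\eta$ and on $\R$ near the arch. Multiply it by a cutoff equal to $1$ on the region which determines $\CO_k$, (b), and (c). The result has bounded Dirichlet norm, by the Caccioppoli inequality. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
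\[ \p[k\text{ is promising}\giv\eta]\geq C^{-1}\,\wt\p[G_k\giv\eta]^2.\]
Off the event in~\eqref{eqn:many}, these conditional probabilities thus have a sum of order $N$. We now apply Lemma~\ref{lem:holder} to the conditional law of $u$ given $\eta$. It shows that, for a smaller $p$, fewer than $pN$ scales are promising with conditional probability at most $e^{-pN}$. Combining this with~\eqref{eqn:tilt} proves the second bound.
\end{proof}

\section{The crossing rule}
\label{sec:crossing}

We first state the main result of this section. It says that lattice paths cross flow lines only in the way that they would if the field were smooth.

\begin{proposition}
\label{prop:rule}
Every sequence $\delta_n\to0$ has a subsequence along which the following holds a.s., in a coupling with $h_{\delta_n}\to h$. If a chart is traversed by a $0$-arc, then for large $n$ it is not crossed by any path of angle $0$. If it is traversed by a $\pi/2$-arc, then for large $n$ all of its crossings by paths of angle $0$ have class $-1$.
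\end{proposition}

We keep the sequence $(k_n)$ from Section~\ref{sec:shortcuts}. We include all crossing events for a countable dense family of charts among the local events of Section~\ref{subsec:markov}. The property that $\theta$-arcs are barriers is the following.
\begin{itemize}
\item[$(P_\theta)$] A.s., a chart which is traversed by a $\theta$-arc has no upward crossing by a test path for all large $n$.
\end{itemize}
We show in Section~\ref{subsec:lower} that the angle in $(P_\theta)$ can be lowered, and in Section~\ref{subsec:bootstrap} that $(P_\theta)$ holds for large angles.

\subsection{Lowering the angle}
\label{subsec:lower}

\begin{lemma}
\label{lem:lower}
There exists $\vartheta_0>0$, depending only on $c$ and $\theta_*$, such that if $\theta$ is admissible and $(P_\theta)$ holds, then $(P_{\theta-\vartheta})$ holds for all $\vartheta\in(0,\vartheta_0)$.
\end{lemma}
\begin{proof}
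\emph{Step 1: Setup.} Let $\Gamma$ be a flow line of angle $\theta-\vartheta$ from a rational point. Let $f\colon\h\to\C\setminus\Gamma$ be a conformal map which takes $\R_+$ to the left side of $\Gamma$ and fixes $\infty$. Given $\Gamma$, the field
\[ u=h\circ f-\chi\arg f'+\theta\chi-\pi\chi/2\]
is a GFF with boundary value $\lambda(s-1)$ on $\R_+$, where $s=\vartheta\chi/\lambda$. Its flow lines of angle $0$ correspond to $\theta$-arcs of $h$. On bounded sets at positive distance from $\R_-$, its law is equivalent to the one in Section~\ref{subsec:trap}. We extend $f$ homeomorphically across $\R_+$ and work in this coordinate. It suffices to exclude upward crossings of $[a,a']\times[-\ep,\ep]$ by test paths, for $0<a<a'$ and arbitrarily small $\ep$.

Let $d=a/4$. By (I3), if $\ep$ is small then with probability close to $1$ no $\theta$-arc of diameter at least $d/2$ stays in $[d,a'+2a]\times[0,\ep]$. We work on this event. For large $L$, let $y_j=j\ep/(2L)$, and consider the $O(L)$ indices with $y_j\in[a/2,a'+a]$. Let $\eta_j$ be the flow line of $u$ from $y_j$. Call $j$ \emph{high} if $\eta_j$ reaches height $\ep/2$ before hitting $[y_{j+1},\infty)$ and before leaving $B(y_j,d)$. After translation and scaling, this is the event $T$ of Lemma~\ref{lem:trap}.

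\emph{Step 2: Every high index has a shortcut.} Fix $j$, and rescale so that $y_j=0$ and $y_{j+1}=1$. For each $k\le N$, take the dyadic square which contains $f(5ir_k)$ and has side comparable to $r_k|f'(5ir_k)|$, with a small fixed ratio. Write it as $64Q_k$. These squares are disjoint. By the distortion theorem, $f$ is as close as we like to a similarity near $f^{-1}(Q_k)$ if the ratio is small. Hence $Q_k$ and its two segments pull back to one of finitely many templates, scaled by $r_k$, up to a small error.

Let $\CO_k$ be the event that $b_{Q_k}\geq1/4$ and that the representative of $h$ used to define $B_{Q_k}$ is the one for which the two framings of the segments agree. Then~\eqref{eqn:template} follows from Lemma~\ref{lem:block} and absolute continuity, with $p_0$ independent of $f$ and $\theta$. We say that $j$ has a \emph{shortcut} if $B_{Q_k}$ occurs for some promising scale $k$.

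Let $p$ be as in Lemma~\ref{lem:trap}, and let $\iota>0$. Suppose that $s$ is so small that $1-\beta<\min(p,\iota)$. Lemma~\ref{lem:trap} and absolute continuity show that, with probability tending to $1$ as $L\to\infty$, there are at most $L^\iota$ high indices and each of them has at least $pN$ promising scales. Call this event $E_0$. It is determined by $h$.

By the distortion theorem there are boundedly many choices for $Q_{k-1}$ given $Q_k$. With probability close to $1$, all of the largest squares $Q_N$ lie in a fixed finite set. We can thus restrict to $C^{N}$ sequences of squares, up to a constant factor. For each $j$ and each such sequence, we apply Proposition~\ref{prop:decouple} with a parameter $\ep_1$. We take $E$ to be the event that $E_0$ occurs, $j$ is high, and $j$ has this sequence of squares, and we take $S$ to be the set of promising scales. Summing, the probability that $E_0$ occurs and some high index has no shortcut is at most
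\[ (1-p_1)^{\lfloor pN/2\rfloor}L^{\iota}+O(L)\,(2C)^N\ep_1^{\lfloor pN/2\rfloor}.\]
We choose $\ep_1$ so that the second term tends to $0$. This determines $p_1$, and we then choose $\iota$ so that the first term tends to $0$. These choices determine $\vartheta_0$, and none of them depends on $\theta$.

\emph{Step 3: A staircase of barriers.} Suppose that every high index has a shortcut. We start at the first grid point, and suppose inductively that we have reached a point of $\eta_j$ in $[y_j,y_{j+1})$.

If $j$ is not high, we continue along $\eta_j$ until it hits $[y_{j+1},\infty)$, say at $x\in[y_{j'},y_{j'+1})$. The line $\eta_{j'}$ starts below $\eta_j$, so it has merged with $\eta_j$ by the point $x$. If $j$ is high, we continue along $\eta_j$ until it has passed the rectangle $R$ of its shortcut. We then jump to the parallel arc $\zeta$, at a point before $R$, and continue along it. After crossing the arch, $\zeta$ is trapped below it and passes through its right endpoint $x\in[y_{j'},y_{j'+1})$. So does $\eta_{j'}$, and hence the two merge. In both cases $j'>j$. We stop once $x>a'+d$.

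This produces $\theta$-arcs $\zeta_0,\ldots,\zeta_m$ of height less than $\ep$. The end of $\zeta_{i-1}$ and the beginning of $\zeta_i$ are the left and right sides of a corridor which runs lengthwise through a blocked rectangle. Each corridor lies in the pocket bounded by $\eta_j$, the plug, $\zeta$, and $\R$. The line $\zeta$ crosses the plug only once, so it does not return to this pocket. Everything constructed later lies on the continuation of $\zeta$ or to its right. The arcs are therefore disjoint, and the corridors are disjoint and meet the arcs only along their sides.

By thickening the arcs and corridors we obtain a chain as in Lemma~\ref{lem:chain}. The framing which it inherits from our coordinate agrees with those of the $\theta$-arcs. Indeed, this is so for $\zeta_0$, which starts on $\R$, and the two sides of each corridor have the same framing.

An upward crossing of $[a,a']\times[-\ep,\ep]$ by a test path contains an upward crossing of the chain. By Lemma~\ref{lem:chain} there are two cases. In the first, it contains an upward crossing of a chart traversed by some $\zeta_i$. This is excluded by $(P_\theta)$. In the second, it runs through a corridor with the direction and framing of the sides of that corridor. It then contains a lengthwise crossing of $R$ with the framing of $R$, which is excluded by $B_{Q_k}$.
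\end{proof}

\subsection{Large angles}
\label{subsec:bootstrap}

Call an arc \emph{clean in $Q$} if it lies in $Q$, its endpoints are on the boundary of its convex hull, and the distance between them is at least a tenth of the side of $Q$. Define
\[ \CK(Q)=\sup\Big\{\tfrac2\pi\alpha(\ell)-\ol H_Q-k\ :\ \ell\text{ is a path of angle }k\in\{0,1,2,3\}\text{ which is clean in }Q\Big\}.\]
This variable is local in $Q$. It is bounded by a function of the side of $Q$ in lattice units, since $H$ is Lipschitz and $\alpha(\ell)$ is within $2\pi$ of the direction of the first step of a clean path $\ell$.

\begin{lemma}
\label{lem:start}
There exists $\ep_0>0$, depending only on $c$, such that the following is true. Suppose that for some $K$ and every square $Q$ of side at most $1$ we have $\limsup_n\p[\CK(Q)>K-k_n]\le\ep_0$. Then $(P_\theta)$ holds for both types and all sufficiently large $\theta$.
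\end{lemma}
\begin{proof}
Call a square $Q$ \emph{good} if the following three conditions hold: $\CK(Q)\le K-k_n$; every $\theta$-arc $\gamma$ which is clean in $Q$ has $\alpha(\gamma)\geq\ol h_Q/\chi+\theta-M$; and $|\ol h_Q-\ol h_{Q'}|\le M$ for all translates $Q'\subseteq3Q$ of $Q$. By (I3) and scale invariance we can choose $M$, independently of $\theta$, so that each small square fails to be good with limiting probability at most $2\ep_0$. On a good square, every clean test path has $\alpha(\ell)\le\ol h_Q/\chi+\pi K/2+\pi$.

For a point $x$ and a radius $r$, cover the circle $\partial B(x,r)$ by the central halves of a bounded number of squares of side $r/100$. Call $(x,r)$ good if all of these squares are good. We use the radii $r=100^{-j}r_0$ for $1\le j\le J$. Take $\ep_0$ small. By Lemma~\ref{lem:peierls} and a union bound over the choice of one square at each radius, the limiting probability that none of these radii is good is at most $100^{-3J}$. So, with probability tending to $1$ as $J\to\infty$, every point of a grid of spacing $100^{-J-3}r_0$ in a given bounded set has a good radius.

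Suppose that a test path $\ell$ is an upward crossing of a chart traversed by a $\theta$-arc $\gamma$. Let $x$ be the first point of $\ell$ on $\gamma$, and let $r$ be a good radius for a grid point next to $x$, with $r_0$ small compared to the chart. Follow both arcs backwards from $x$ until they leave $B(x,r)$. These two pieces meet only at $x$, and the crossing is upward, so their values of $\alpha$ differ by at most $2\pi$. The initial part of each piece, stopped at distance $r/500$ from its start, is clean in one of the good squares. Passing to it changes $\alpha$ by at most $\pi$. Comparing the two bounds gives $\theta\le C(|K|+M+1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rule}]
Let $K(r)$ be the least integer $K\geq0$ such that $\p[\CK(Q)>K]\le\ep_0$ for all squares of side at most $r$ in lattice units. It is finite and nondecreasing. We first show that it is bounded.

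If not, there are squares $Q_n$ of side $r_n\to\infty$ with $K_n:=K(r_n)\to\infty$ and $\p[\CK(Q_n)>K_n-1]>\ep_0$. Take $\delta_n=1/r_n$ and $k_n=-K_n$, so that $Q_n$ becomes the unit square after a translation. Lemma~\ref{lem:start} applies with $K=0$. Every angle is admissible, so by Lemma~\ref{lem:lower} the property $(P_\theta)$ holds for every $\theta\in\R$ and both types.

By Lemma~\ref{lem:local} and compactness, there are finitely many polygons of diameter less than $1/20$ which between them surround every point of the unit square. Thicken each of them to a closed chain of charts. Suppose that $\CK(Q_n)>K_n-1$, and let $\ell$ be a clean path which shows this. Then $\ell$ crosses one of the closed chains on its way out from its starting point. As the starting point is on the boundary of the convex hull, the class of the first such crossing is at least $K_n/2-C$. Here and in the rest of this paragraph $C$ is random but does not depend on $n$. By Lemma~\ref{lem:chain} in the universal cover of the chain, $\ell$ contains a crossing of class $j\geq K_n/2-C$ of one of the charts. Lower its framing by $j\pi$, reversing it if $j$ is odd. We obtain an upward crossing with angle at most $-K_n+C$. Finally, lower the framings of both the crossing and the side of the polygon by a bounded multiple of $2\pi$. The crossing becomes a test path, which contradicts $(P_\theta)$ for one of finitely many $\theta$. Hence $\p[\CK(Q_n)>K_n-1]\to0$, a contradiction.

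Now take any sequence $\delta_n\to0$ and $k_n\equiv0$. Lemma~\ref{lem:start} applies with $K=\sup_rK(r)$. Since $\theta_*$ is arbitrary, Lemma~\ref{lem:lower} gives $(P_\theta)$ for all $\theta>0$ and both types. For a fixed chart, the indicator that it is traversed by a $\theta$-arc is continuous in probability in $\theta$, so $(P_0)$ holds as well.

By the symmetry $H\mapsto H+k$, paths of either type with angle at most $k$ do not cross $\theta$-arcs upward when $\theta\geq k\pi/2$. A crossing of class $j$ by a path of angle $0$ gives an upward crossing with angle $-2j$. This excludes all classes $j\geq-\theta/\pi$ for $\theta\in\{0,\pi/2\}$. By reflection, all classes with $j+1\le-\theta/\pi$ are excluded too. No class remains for $\theta=0$, and only $j=-1$ remains for $\theta=\pi/2$.
\end{proof}

\section{Convergence: proofs of Theorems~\ref{thm:flow} and~\ref{thm:peano}}
\label{sec:convergence}

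\begin{proof}[Proof of Theorem~\ref{thm:flow}]
It suffices to show that, along a subsequence as in Proposition~\ref{prop:rule}, each lattice path converges a.s.\ to the corresponding flow line. By symmetry we may take $k=0$. Write $\eta_n=\eta^{\delta_n}_{z,0}$ and $\eta=\eta_{z,0}$.

First suppose that a piece of $\eta_n$ stays within distance $o(1)$ of a subarc of $\eta$. Then it cannot travel a fixed distance backwards along $\eta$. If it did, it would cross one of the transversal arcs of Lemma~\ref{lem:local}(i) from right to left.

Fix $r>0$ and a gate around $z$ inside $B(z,r)$. Attach to it a short stem, consisting of the common continuation of its two $0$-arcs. By (I1), $\eta$ leaves the gate along this stem. Consider the first exit of $\eta_n$ from a thin neighborhood of the gate and stem. It cannot be through either side, as $\eta_n$ would then have crossed a $0$-arc. It cannot be through the base, as $\eta_n$ would then have crossed a $\pi/2$-arc from right to left. So for large $n$ the exit is through the end of the stem. Hence there are $0<t_0<t_1$ with $\eta([0,t_0])\subseteq B(z,r)$ such that, after an initial part in $B(z,r)$, the path $\eta_n$ has a piece which converges to $\eta|_{[t_0,t_1]}$ modulo reparameterization.

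Let $t_*$ be the supremum of the times $t_1$ for which this holds, and suppose that $t_*<\infty$. By Lemma~\ref{lem:local}(i), there are $0$-arcs which merge into $\eta$ from the left and from the right at times in $(t_0,t_*)$. There is also a $\pi/2$-arc which crosses $\eta$ at a later time $t<t_*$. Once it has passed this crossing, $\eta_n$ is inside any given thin tube around $\eta([t,t_*+1])$ for large $n$.

It cannot leave the tube through its back, because of the $\pi/2$-arc. Nor can it leave through the left side. Indeed, $\eta_n$ passed at positive distance to the right of the left tributary before the latter merged, so it would then have crossed the $0$-arc formed by this tributary and $\eta$. The right side is symmetric. Thus $\eta_n$ reaches the front of the tube, and it does so without backtracking. This contradicts the definition of $t_*$. So $t_*=\infty$, and since $r$ was arbitrary the theorem follows.
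\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:peano}]
We apply Theorem~\ref{thm:flow} for a countable dense set of starting points, in a coupling with $h_\delta\to h$. It then holds in probability for every fixed starting point. Let $\tau(z)$ be the time at which $\eta'$ visits $z$, and let $\tau_{\delta,R}(z)$ be the time of least absolute value at which $\eta'_{\delta,R}$ visits the face containing $z$.

Fix $z$. By the definition of $\eta'$, the quantity $|\tau(z)|$ is the area of the set of points $w$ whose flow line lies between those from $0$ and from $z$. This set is bounded. Likewise, the part of $\eta'_{\delta,R}$ between its visits to $0$ and $z$ covers the faces whose paths lie between the paths from $0$ and from $z$.

Take $R$ so large that the flow lines from all of the points $w$ above merge with those from $0$ and $z$ inside $(-R,R)^2$. For a fixed $w$ in the square, the three lattice paths converge up to their exit from the square, and they cannot cross each other. Their cyclic order therefore agrees with that of the limiting flow lines, with probability tending to $1$. Integrating over $w$ shows that $\tau_{\delta,R}(z)\to\tau(z)$ in probability as $\delta\to0$ and then $R\to\infty$. The same holds for the other visits to the face containing $z$.

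Both curves are parameterized by area, and the set of $z$ with $|\tau(z)|<T$ has area $2T$. Changing variables, we find that in probability
\[ \int_{-T}^T\big(|\eta'_{\delta,R}(t)-\eta'(t)|\wedge1\big)\,dt=\int_{\{|\tau|<T\}}\big(|z-\eta'(\tau_{\delta,R}(z))|\wedge1\big)\,dz+o(1).\]
The right hand side tends to $0$ because $\eta'$ is continuous and $\eta'(\tau(z))=z$.
\end{proof}

\end{document}
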